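\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\db}{\bar\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dv}{div}

\title{On the absence of flat bands in photonic crystal fibers\\ of arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Maxwell system in an isotropic medium which is constant along one axis and periodic across it. The permittivity and the permeability may jump, by arbitrary factors, across a network of curves with corners and junctions. We prove that for every value of the propagation constant the operator on the cross-section has no non-zero eigenvalues, and is absolutely continuous outside its kernel. No symmetry, smallness or genericity is assumed. The main step concerns the planar conductivity equation: its exponential solutions with a large parameter $\tau$ are shown to differ in modulus from $e^{\tau z}$ by a factor $\tau^{o(1)}$, uniformly up to the interfaces. This allows the coupling of the two polarisations to be absorbed. A flat band is then excluded by counting Bloch waves on a slowly growing supercell.
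\end{abstract}

\section{Problem formulation and main result}

Let a medium in $\RR^3$, with coordinates $(x,y,x_3)$, have scalar permittivity $\epsilon(x,y)$ and permeability $\mu(x,y)$. The field $e^{i(kx_3-\omega t)}(E,H)(x,y)$, with frequency $\omega$ and propagation constant $k\in\RR$, solves Maxwell's equations when
\begin{equation}\label{max}
\nabla_k\times E=i\omega\mu H,\qquad \nabla_k\times H=-i\omega\epsilon E,\qquad \nabla_k:=(\partial_x,\partial_y,ik).
\end{equation}
This is the spectral problem for the operator
\[
\M_k(E,H):=\big(i\epsilon^{-1}\nabla_k\times H,\ -i\mu^{-1}\nabla_k\times E\big).
\]
On its maximal domain, $\M_k$ is self-adjoint in $[L^2(\RR^2)]^6$ with the squared norm $\int\epsilon|E|^2+\mu|H|^2$.

We fix a lattice $\Lambda\subset\RR^2$ and consider the following coefficients.

\begin{defn}\label{adm}
An \emph{interface} $\Gamma$ is the union of the $\Lambda$-translates of finitely many compact, simple, regular $C^2$ arcs. Two distinct arcs may meet only at end points, called \emph{vertices}, and their outgoing tangent directions at a common vertex must differ. A $\Lambda$-periodic function $\sigma$ is \emph{admissible} if it lies between two positive constants and, for some interface $\Gamma$, it is locally Lipschitz in $\RR^2\setminus\Gamma$ with bounded gradient.
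\end{defn}

Arrays of disjoint circular, elliptic, polygonal or coated inclusions are admissible. So are honeycomb and kagome claddings, and checkerboards.

An eigenvalue $\omega\ne0$ of $\M_k$ is called a \emph{flat band}. It would describe a beam which travels along a perfectly periodic fiber without spreading. Our main result excludes this.

\begin{thm}\label{main}
Let $\epsilon$ and $\mu$ be admissible, and let $k\in\RR$. Then $\M_k$ has no non-zero eigenvalues, and its restriction to $(\ker\M_k)^\perp$ has purely absolutely continuous spectrum.
\end{thm}

\begin{rem}
For smooth isotropic coefficients which are periodic in three directions, absolute continuity is due to Morame \cite{Mo}. Suslina \cite{Su} reduced the regularity to two Sobolev derivatives. Their proofs pass to a matrix Schr\"odinger operator whose potential contains derivatives of $\epsilon$ and $\mu$, and they do not allow jumps. For non-smooth anisotropic coefficients eigenvalues can occur \cite{De}. The non-smooth isotropic case is recorded as open in \cite{FP}; see also \cite[Remark 3.5]{DL}.

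Theorem \ref{main} answers this question for piecewise smooth fibers, at each individual $k$. Such a statement does not follow from absolute continuity of the three-dimensional operator, which is a direct integral over $k$. We do not treat discontinuous crystals which vary in all three directions, nor interfaces with cusps.
\end{rem}

\begin{rem}
For $k=0$ the system splits into two scalar equations, while for $k\ne0$ the polarisations are coupled. The scalar planar results of \cite{BS,SS} require some regularity of the determinant of the coefficient matrix, which excludes isotropic jumps. Rough scalar operators have been treated under a reflection symmetry \cite{TF}, following \cite{Fr}, and for generic coefficients \cite{FH}.
\end{rem}

The theorem has the following dynamical consequence.

\begin{cor}
Let $\epsilon,\mu$ be admissible and $U\perp\ker\M_k$. Then $\norm{e^{-it\M_k}U}_{L^2(D)}\to0$ as $t\to\infty$, for every bounded set $D\subset\RR^2$.
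\end{cor}
\begin{proof}
By density we may assume $U=g(\M_k)U$ with $g\in C_0^\infty(\RR\setminus\{0\})$. By Theorem \ref{main} and the Riemann--Lebesgue lemma, $e^{-it\M_k}U\rightharpoonup0$. These fields have bounded curls and satisfy $\nabla_k\cdot\epsilon E=\nabla_k\cdot\mu H=0$. Multiply them by a cut-off function and apply Lemma \ref{compact} on a large torus.
\end{proof}

As in the method of Thomas \cite{Th}, we shall use Bloch waves whose quasimomentum has a large imaginary part $\tau$. Such a wave gives four solutions of conductivity equations, with a relative error $O(1/\tau)$. Sections \ref{sec2} and \ref{sec3} provide estimates which are strong enough to absorb this error. Theorem \ref{main} is proved in Section \ref{sec4}. The facts we need from Floquet theory are in the Appendix.

\section{The conductivity equation and some properties of its solutions}\label{sec2}

In this section we fix an admissible $\sigma$ and factorise the solutions of the associated conductivity equation. We write $z=x+iy$, $\db=(\partial_x+i\partial_y)/2$, $\partial=(\partial_x-i\partial_y)/2$ and $B_r=B(0,r)$. Constants $C$ may depend on the coefficients, but not on the parameters $R$ and $\tau$ below.

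We make two normalisations. First, by Sard's theorem, the grid of lines bounding the period cells can be translated so that it avoids the vertices, crosses $\Gamma$ transversally, and has no node on $\Gamma$. We add this grid to $\Gamma$. After subdividing the arcs, $\Gamma$ is again an interface.

Second, we parametrise each arc by length, $\zeta(l)=x(l)+iy(l)$, and call its left side the $+$ side. The tangent angle is a $C^1$ function of $l$. By Sard's theorem we can rotate the axes so that the horizontal direction is a regular value of the tangent angle and is not attained at any vertex. The set $\Sigma\subset\Gamma$ on which $y'=0$ is then finite modulo $\Lambda$, and
\begin{equation}\label{slope}
C^{-1}\delta(\zeta)\le|y'(\zeta)|\le C\delta(\zeta)\quad(\zeta\in\Gamma),\qquad \delta(\zeta):=\min\{1,\dist(\zeta,\Sigma)\}.
\end{equation}
Both choices can be made for finitely many coefficients at once.

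For $R\ge2$ let $\Pi_R\supset B_{8R}$ be a closed parallelogram made of period cells, of diameter at most $CR$. In Sections \ref{sec2} and \ref{sec3} we replace $\sigma$ by $1$ outside $\Pi_R$. Its jumps then lie on $\Gamma_R:=\Gamma\cap\Pi_R$.

For $f=u+iv$, with $u,v$ real, put
\[
f^\sigma:=\sigma^{1/2}u+i\sigma^{-1/2}v,\qquad
\B f:=\sigma^{1/2}\db u+i\sigma^{-1/2}\db v .
\]
With $\nu:=(1-\sigma)/(1+\sigma)$ we have $|\nu|\le\kappa<1$ and
\begin{equation}\label{belt}
\B f=\frac{(\sigma u_x-v_y)+i(\sigma u_y+v_x)}{2\sqrt\sigma}
=\frac{1+\sigma}{2\sqrt\sigma}\,\big(\db f-\nu\,\overline{\partial f}\big).
\end{equation}
Thus solutions $f\in H^1_{\rm loc}$ of $\B f=0$ are quasiregular, hence continuous, and satisfy $\dv\sigma\nabla u=\dv\sigma^{-1}\nabla v=0$. We refer to \cite{AIM} for the standard facts on quasiregular maps. Direct calculation gives
\begin{equation}\label{rules}
\B(\phi f)=\phi\,\B f+f^\sigma\db\phi\quad\text{for real }\phi,\qquad
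\db f^\sigma=\B f+q\,\overline{f^\sigma}\quad\text{off }\Gamma_R,
\end{equation}
where $q:=\frac12\db\log\sigma$ is computed off $\Gamma_R$ and is bounded. If $f$ is continuous, the one-sided limits of $h=f^\sigma$ on an arc satisfy
\begin{equation}\label{jump}
h_+=\alpha h_-+\beta\,\overline{h_-},\qquad h_-=\alpha h_+-\beta\,\overline{h_+},
\end{equation}
where $\alpha=\cosh t$, $\beta=\sinh t$ and $t=\frac12\log(\sigma_+/\sigma_-)$. Since $|\beta|<\alpha$, the function
\[
J:=\Log(h_+/h_-)=\Log\big(\alpha+\beta\,\overline{h_-}/h_-\big)
\]
satisfies $|J|\le C$ wherever $f\neq0$. Here $\Log$ is the principal branch. The bound does not depend on $f$, and it leads to the following version of the Bers--Vekua similarity principle \cite{Ve}.

\begin{lem}\label{sim}
Let $D$ be a disc or the plane, let $f\not\equiv0$ solve $\B f=0$ in $D$, and let $h=f^\sigma$. Then $h=e^s\psi$ in $D\setminus\Gamma_R$, where $\psi$ is holomorphic in $D$, has the same zeros as $f$, and
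\begin{equation}\label{s}
s(z)=\frac1{2\pi i}\int_{\Gamma_R\cap D}\frac{J(\zeta)\,d\zeta}{\zeta-z}
-\frac1\pi\int_{\Pi_R\cap D}\frac{(q\bar h/h)(\zeta)}{\zeta-z}\,dA(\zeta).
\end{equation}
\end{lem}

We first record some bounds for \eqref{s}. Fix a smooth non-decreasing function $\chi$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Define $s^r(z)$ by inserting the factor $\chi(|\zeta-z|/r)$ into both integrals in \eqref{s}.

\begin{lem}\label{sb}
For $z\notin\Gamma$ and $z_0\in\CC$,
\begin{align}
&|s^r(z_0)|\le C\big(R+\log(1/r)\big),\quad |s^r(z_0)-s^{2r}(z_0)|\le C &&(0<r\le1),\label{b1}\\
&|s(z)-s^r(z_0)|\le C\Big(1+\log_+\frac r{\dist(z,\Gamma)}\Big) &&(|z-z_0|\le r\le1/R),\label{b2}\\
&|s(z)|\le C\Big(R+\log_+\frac1{\dist(z,\Gamma)}\Big).\label{b3}
\end{align}
The mean square of the right-hand side of \eqref{b2} over $B(z_0,r)$ is at most $C$. The mean of $|s|$ over any unit disc is at most $CR$.
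\end{lem}

\begin{proof}
Let $m$ be the sum of length on $\Gamma_R$ and area on $\Pi_R$. Then $s$ is the Cauchy integral of a density which is bounded with respect to $m$. Also $m(B(z_0,r))\le C\min\{r+r^2,R^2\}$. Summation over dyadic annuli gives, for $r\le1$,
\[
\int_{|\zeta-z_0|\ge r}\frac{dm}{|\zeta-z_0|}\le C\Big(R+\log\frac1r\Big),\qquad
\int_{|\zeta-z_0|\ge r}\frac{dm}{|\zeta-z_0|^2}\le C\Big(\frac1r+\log R\Big).
\]
The first of these bounds, and the bound on $m$, give \eqref{b1}. In \eqref{b2}, the region $|\zeta-z_0|\ge2r$ contributes at most $Cr(1/r+\log R)\le C$. The remaining region is estimated by dyadic annuli around $z$. Taking $z_0=z$ and $r=1/R$ gives \eqref{b3}. Finally, for $r\le1$ and $\lambda\le1$, the points of $B(z_0,r)$ within $\lambda r$ of $\Gamma$ have area at most $C\lambda r^2$. This yields the statements on means.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sim}]
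By the Stoilow factorisation, the zeros of $f$ are isolated and have positive winding numbers, and $\log|f|\in L^2_{\rm loc}$. The quotient $h/f$ lies in a compact subset of the right half-plane. Hence $b:=\Log(h/f)$ is bounded, and $b_+-b_-=J$.

Consider a small disc in which $f\ne0$. By \eqref{rules}, $\db(\log f+b)=q\bar h/h$ off $\Gamma_R$. The jump of $\log f+b$ across each arc is $J$. The vertices do not contribute to the distributional derivative, because this function is bounded. Therefore $\log f+b$ and $s$ have the same $\db$-derivative in the sense of distributions, and $\log f+b-s$ is holomorphic.

It follows that $\psi:=fe^{b-s}$ is holomorphic and non-zero away from the zeros of $f$. There $b-s$ is continuous and single-valued, so $\psi$ and $f$ have the same winding number $j\ge1$ around any zero $z_0$ of $f$. Near $z_0$ the harmonic function $\log|\psi|$ is square integrable, by Lemma \ref{sb}. It is thus the sum of $j\log|z-z_0|$ and a function harmonic at $z_0$. So $\psi$ extends holomorphically and vanishes at $z_0$.
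\end{proof}

\section{Growth of the exponential solutions}\label{sec3}

In this section we shall estimate the exponential solutions of Astala and P\"aiv\"arinta. Their Theorem 4.2 in \cite{AP} states the following, after a dilation. If $\nu$ is real, measurable and compactly supported, with $|\nu|\le\kappa<1$, and if $\tau\in\CC$, then $\db f=\nu\overline{\partial f}$ has a solution $f_\nu\in W^{1,p}_{\rm loc}(\CC)$, for some $p>2$, with $f_\nu=e^{\tau z}(1+O(1/z))$ at infinity.

We take $\tau>0$. For $c\in\CC$ we put
\[
F_c:=(\re c)f_\nu+i(\im c)f_{-\nu},\qquad h_c:=F_c^\sigma .
\]
Then $\B F_c=0$ and $F_c=e^{\tau z}(c+O(1/z))$. Apply Lemma \ref{sim} with $D=\CC$ and $c\neq0$. Since $s\to0$ at infinity, Liouville's theorem gives
\begin{equation}\label{hc}
h_c=c\,e^{\tau z+s}.
\end{equation}
In particular $F_c$ has no zeros.

For a fixed measurable conductivity, \cite{AP} gives $\log|F_1|-\tau x=o(\tau)$. We need a much stronger bound.

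\begin{prop}\label{growth}
For every $\eta>0$ there is $\tau_0$ such that, for $\tau\ge\tau_0$, $2\le R\le\log\tau$ and $|c|=1$, the function $s$ in \eqref{hc} satisfies
\[
\sup_{\CC\setminus\Gamma_R}|\re s|\le CR+\eta\log\tau .
\]
\end{prop}

The bound $|J|\le C$ alone gives $C(R+\log\tau)$, with a constant which grows with the contrast. The proof will show that all but boundedly many of the dyadic scales make a small contribution.

\subsection{Local behaviour at the interface}

We begin with a compactness statement. The variation of the phase $\tau y$ matters here only along $\Gamma_R$.

\begin{lem}\label{holder}
Let $2r\le1/R$. Suppose that $\theta$ is a real Lipschitz function on $B(z_0,2r)$, with $|\nabla\theta|\le A/r$ and $\theta=\tau y$ on $\Gamma_R$. Define $G$ by $G^\sigma=c\,e^{s+i\theta}$, where $|c|=1$, and put
\[
w:=s-s^{2r}(z_0)+i\big(\theta-\theta(z_0)\big)-\Log(G^\sigma/G).
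\]
Then $w$ extends continuously across $\Gamma_R$, and differs by a constant from a branch of $\log G$. Moreover $w(z_0+r\,\cdot)$ has norm at most $C(A)$ in a fixed H\"older space on $B_1$. In particular,
\begin{equation}\label{point}
|s(z)-s^{2r}(z_0)|\le C(A),\qquad z\in B(z_0,r)\setminus\Gamma_R.
\end{equation}
\end{lem}

\begin{proof}
We have $G^\sigma=e^{-\tau z+i\theta}h_c$, and the factor $e^{-\tau z+i\theta}$ is positive on $\Gamma_R$. Hence $G$ has the limit $e^{-\tau x}F_c$ at each point of $\Gamma_R$, from every side. So $G$ is continuous, has no zeros, and belongs to $H^1$. Also $\Log(G^\sigma/G)-b$ tends to zero at $\Gamma_R$, where $b=\Log(h_c/F_c)$. Since $s-b$ is continuous, so is $w$.

Off $\Gamma_R$ we have $|\db s|\le C$. Then \eqref{rules} gives $|\B G|\le C(A)|G|/r$. By \eqref{belt},
\[
|\db w|\le\kappa|\partial w|+C(A)/r .
\]
By Lemma \ref{sb}, the mean square of $w$ over $B(z_0,2r)$ is at most $C(A)$. After rescaling, $w$ therefore solves $\db w-\lambda\,\partial w=g$ in $B_2$, with $|\lambda|\le\kappa$, $|g|\le C(A)$ and $\norm w_{L^2}\le C(A)$. The interior $W^{1,p}$ estimate for the Beltrami equation holds for some $p>2$ depending only on $\kappa$, see \cite{AIM}. It gives the H\"older bound.
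\end{proof}

The next lemma identifies $J$ on scales at which the arc is nearly straight and the phase is nearly linear. In all sequences below $\tau\to\infty$, while $R\in[2,\log\tau]$ and the unimodular constant $c$ may vary. We omit the index of the sequence.

\begin{lem}\label{blow}
Let points $\zeta_0=\zeta(l_0)\in\Gamma_R$ and radii $r>0$ satisfy
\[
\dist(\zeta_0,\{\text{vertices}\})/r\to\infty,\qquad \tau r^2\to0,\qquad \tau r\,y'(l_0)\to a\in\RR .
\]
Then, along a subsequence, $\alpha(\zeta_0)$ and $\beta(\zeta_0)$ have limits $\alpha$ and $\beta$, and $J(\zeta(l_0+rX))$ converges, locally uniformly in $X\in\RR$, to
\begin{equation}\label{Jlim}
\begin{cases}
\ \ \,\Log(\alpha+\beta\gamma e^{-2iaX}),& a\le0,\\
-\Log(\alpha-\beta\gamma e^{-2iaX}),& a>0,
\end{cases}
\end{equation}
where $\gamma$ is a constant with $|\gamma|=1$.
\end{lem}

\begin{proof}
\emph{Step 1: the limit problem.} Put $z=\zeta_0+r\zeta'(l_0)Z$. As there are no cusps, each fixed disc in the $Z$-plane eventually meets only one arc. This arc converges in $C^1$ to the real axis, with its $+$ side above. On each side $\sigma$ converges to a constant, along a subsequence.

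Let $\theta$ be the function of $\re Z$ which equals $\tau y$ on this arc. Since $\tau r^2\to0$ and $y''$ is bounded, $\theta-\theta(\zeta_0)\to a\re Z$ in $C^1_{\rm loc}$. Also $Rr\to0$, so Lemma \ref{holder} applies on every fixed disc in the $Z$-plane.

Pass to a subsequence along which $w$ and $G/|G|$ converge locally uniformly. The quotient $G^\sigma/G$ is a continuous function of $\sigma$ and $G/|G|$. Consequently $\exp(s-s^r(\zeta_0))$ converges on each side of the arc, together with its boundary values. The limits $m_\pm$ are continuous and non-zero in the closed upper and lower half-planes. They are holomorphic inside, since $|\partial s/\partial\bar Z|\le Cr$.

Let $z_1$ be the point with coordinate $Z$. Compare $s^{2r}(z_1)$ with $s^r(\zeta_0)$ by passing to a scale of order $(2+|Z|)r$. By \eqref{b1} and \eqref{b2} they differ by at most $C\log(2+|Z|)$. Combining this with \eqref{point} at the centre $z_1$, where eventually one may take $A=|a|+1$, we find that $m_\pm$ grow at most polynomially.

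Finally, \eqref{jump} and \eqref{hc} give, for a constant $\gamma_0$ with $|\gamma_0|=1$,
\begin{equation}\label{RH}
m_+=\alpha m_-+\beta\gamma_0e^{-2iaX}\,\overline{m_-},\qquad
m_-=\alpha m_+-\beta\gamma_0e^{-2iaX}\,\overline{m_+}\qquad(X\in\RR),
\end{equation}
and $J$ converges to $\Log(m_+/m_-)$.

\emph{Step 2: its solutions.} Suppose $a\le0$, so that $|e^{-2iaZ}|\le1$ in the upper half-plane. Write $m^*(Z)=\overline{m(\bar Z)}$. Define $\Phi=m_-$ in the lower half-plane, and
\[
\Phi=\alpha^{-1}\big(m_+-\beta\gamma_0e^{-2iaZ}m_-^*\big)
\]
in the upper half-plane. By \eqref{RH}, $\Phi$ is entire. It grows at most polynomially, so it is a polynomial. It has no zeros in the closed lower half-plane.

In the upper half-plane $m_+=\alpha\Phi+\beta\gamma_0e^{-2iaZ}\Phi^*$. The ratio $|\Phi^*/\Phi|$ equals $1$ on $\RR$ and tends to $1$ at infinity, and $|\beta|<\alpha$. By Rouch\'e's theorem, $\Phi$ and $m_+$ have the same number of zeros in every large upper half-disc. That number is zero. Hence $m_-=\Phi$ is constant, which gives \eqref{Jlim}.

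For $a>0$ the second relation in \eqref{RH}, with the half-planes exchanged, shows in the same way that $m_+$ is constant.
\end{proof}

For $a=0$ the limit \eqref{Jlim} is constant. For $a\ne0$ its mean over a period is $-\operatorname{sign}(a)\log\alpha$, which is \emph{real}. We accordingly define on $\Gamma_R$ the bounded real function
\[
J_0:=-\operatorname{sign}(y')\log\alpha .
\]
It is the analogue of the scalar factor in the Deift--Zhou treatment of oscillatory Riemann--Hilbert problems \cite{DZ}.

\subsection{Summation over scales}

\begin{proof}[Proof of Proposition \ref{growth}]
\emph{Step 1: reduction to a dyadic sum.} The area integral in \eqref{s} is $O(R)$. The real part of the line integral is harmonic off $\Gamma_R$ and tends to zero at infinity. Apply \eqref{point} with $\theta=\tau y$ and $r=1/(2\tau)$, and use the maximum principle. It then suffices to estimate $\re s^{1/\tau}(z_0)$ for $z_0\in\Gamma_R$.

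Fix such a point and put
\[
r_*:=\frac1{\tau\max\{\delta(z_0),\tau^{-1/2}\}},\qquad
K_r(\zeta):=\frac{\chi(|\zeta-z_0|/r)-\chi(|\zeta-z_0|/2r)}{2\pi i\,(\zeta-z_0)} .
\]
The kernel $K_r$ is supported in $r\le|\zeta-z_0|\le4r$, and $|K_r|+r|\nabla K_r|\le C/r$. Define
\[
I(r):=\int_{\Gamma_R}JK_r\,d\zeta\quad(r<r_*),\qquad
I(r):=\int_{\Gamma_R}(J-J_0)K_r\,d\zeta\quad(r\ge r_*).
\]
Then $|I(r)|\le C$ for $r\le1$. In the sums below, $r$ runs over the numbers $2^j/\tau$ with $j\ge0$ which do not exceed $1/\log\tau$.

Since $J_0$ is real and the sum of the kernels telescopes,
\[
\Big|\re\sum_{r\ge r_*}\int_{\Gamma_R}J_0K_r\,d\zeta\Big|\le C\int_{\Gamma\cap B(z_0,1)}|d\arg(\zeta-z_0)|\le C .
\]
To see the last inequality, let $\zeta(l_0)$ be the point of a given arc nearest to $z_0$, at distance $\rho$. On that arc
\[
\Big|\frac d{dl}\arg(\zeta(l)-z_0)\Big|\le C\,\frac{\rho+(l-l_0)^2}{(\rho+|l-l_0|)^2},
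\]
and the integral of the right-hand side is bounded uniformly in $\rho\geq0$. Together with \eqref{b1}, this gives
\begin{equation}\label{sum}
|\re s^{1/\tau}(z_0)|\le\sum_r|I(r)|+C(R+\log\log\tau).
\end{equation}

We claim that $I(r)\to0$ along every sequence of parameters for which $\tau\to\infty$, $1/\tau\le r\le1/\log\tau$, and $r/r_*$ tends to $0$ or to $\infty$.

\emph{Step 2: the case $r/r_*\to0$.} Since $r\ge1/\tau$, we have $\tau r_*\to\infty$, and so $\delta(z_0)\to0$. Thus $z_0$ stays away from the vertices. Moreover $\tau r^2\le(r/r_*)^2\to0$, and $\tau r|y'(z_0)|\le Cr/r_*\to0$ by \eqref{slope}. Lemma \ref{blow} applies with $a=0$. Along subsequences the rescaled $J$ tends to a constant and the arc tends to a line through $z_0$. As $K_r$ is odd about $z_0$, we obtain $I(r)\to0$.

\emph{Step 3: the case $r/r_*\to\infty$.} Put $\lambda=\max\{\delta(z_0),r\}$. Since $\max\{\tau r\delta(z_0),\sqrt\tau\,r\}\to\infty$, we have
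\[
\tau\lambda^2\ge\tau\lambda r\to\infty .
\]
Fix $\eta_1\in(0,1)$. Call a point of $\Gamma_R\cap\overline{B(z_0,4r)}$ \emph{good} if its distance from $\Sigma$ and from the vertices is at least $\eta_1r$. The other points have total length at most $C\eta_1r$.

At a good point $\zeta$ we have $\delta(\zeta)\ge\max\{\eta_1r,\delta(z_0)-4r\}\ge\eta_1\lambda/5$. By \eqref{slope},
\[
r(\zeta):=\frac1{\tau|y'(\zeta)|}\le\frac C{\eta_1\tau\lambda}.
\]
Hence $r(\zeta)/r\to0$ and $\tau r(\zeta)^2\to0$, uniformly over good points. Lemma \ref{blow} therefore applies to any sequence of good points, with radius $r(\zeta)$ and, along a subsequence, $a=\pm1$. It shows that the mean of $J-J_0$ over the arc of length $\pi r(\zeta)$ starting at $\zeta$ tends to zero, uniformly over good points.

Moving along each arc of $\Gamma_R$, cover the good points by non-overlapping short arcs of this kind, starting each at the first available good point. Their total length is at most $Cr$. On each of them $K_r(\zeta(l))\zeta'(l)$ varies by $o(1/r)$. So they contribute $o(1)$ to $I(r)$. The uncovered part contributes at most $C\eta_1$. Since $\eta_1$ is arbitrary, the claim follows.

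\emph{Step 4: conclusion.} By the claim, for each $\eta>0$ there are $T$ and $\tau_0$ such that $|I(r)|\le\eta/4$ whenever $\tau\ge\tau_0$ and $r/r_*\notin[1/T,T]$. This is uniform in $z_0$, $c$ and $R$. The sum in \eqref{sum} has at most $\log_2\tau$ terms, and at most $1+2\log_2T$ of them have $r/r_*\in[1/T,T]$. Increasing $\tau_0$, we obtain the proposition.
\end{proof}

\section{Absence of flat bands}\label{sec4}

In this section we bound the dimension of a space of approximate solutions on a supercell, and deduce Theorem \ref{main}. Dimension counting by imposing vanishing conditions is also used, for Schr\"odinger operators, in \cite{BK}.

Let $Q$ be a period cell and put
\[
n:=\big\lceil(\log\tau)^{3/4}\big\rceil .
\]
Let $L^2_\tau$ be the space of $f\in L^2_{\rm loc}(\RR^2)$ for which $e^{-\tau x}f$ is $n\Lambda$-periodic. Put $\norm f_\tau:=\norm{e^{-\tau x}f}_{L^2(nQ)}$ and $H^1_\tau:=L^2_\tau\cap H^1_{\rm loc}$.

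\subsection{A bound on the number of approximate solutions}

Let $\sigma_1,\dots,\sigma_m$ be admissible, with associated operators $\B_1,\dots,\B_m$. We choose the axes as in Section \ref{sec2} for all of them.

\begin{prop}\label{dim}
Let $\tau$ be sufficiently large. Let $W\subset[H^1_\tau]^m$ be a real-linear subspace such that
\[
\sum_j\norm{\B_jf_j}_\tau\le\tau^{-1/2}\sum_j\norm{f_j}_\tau\qquad\text{for all }f\in W .
\]
Then $\dim_\RR W\le C\log\tau$.
\end{prop}

The proof uses two lemmas, each concerning a single coefficient. Take $R=C_0n$, with $C_0\geq2$ fixed so that $nQ\subset B_R$. The truncation of $\sigma$ does not alter it in $B_{8R}$. By Proposition \ref{growth}, there is $L=o(\log\tau)$ such that
\begin{equation}\label{two}
e^{\tau x-L}|c|\le|h_c(z)|\le e^{\tau x+L}|c|,\qquad c\in\CC,\ z\notin\Gamma_R .
\end{equation}

\begin{lem}\label{inv}
There is a real-linear map $\mathcal G:L^2(B_{8R})\to H^1(B_{8R})$ such that $\B\mathcal Gg=g$ and
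\[
\norm{e^{-\tau x}\mathcal Gg}_{L^2(B_{8R})}\le CRe^{4L}\norm{e^{-\tau x}g}_{L^2(B_{8R})} .
\]
\end{lem}

\begin{proof}
Write $h_c=Pc+\tilde P\bar c$, where $P=(h_1-ih_i)/2$ and $\tilde P=(h_1+ih_i)/2$. The real-linear map $c\mapsto F_c(z)$ is invertible and continuous in $z$, and it preserves orientation near infinity. Hence it preserves orientation for all $z$, and so does $c\mapsto h_c(z)$. By \eqref{two},
\[
|P|-|\tilde P|\ge e^{\tau x-L},\qquad |P|+|\tilde P|\le e^{\tau x+L},\qquad |\tilde P/P|\le1-e^{-2L}.
\]
We seek $\mathcal Gg=(\re\phi)F_1+(\im\phi)F_i$ with $\phi\in H^1(B_{8R})$. This function lies in $H^1$, since $F_1,F_i\in W^{1,p}_{\rm loc}$ with $p>2$. By \eqref{rules}, the equation becomes
\[
P\,\db\phi+\tilde P\,\overline{\partial\phi}=g .
\]
Let $\phi$ be the Cauchy transform of a function $\rho$ supported in $B_{8R}$. Then $\db\phi=\rho$ and $\partial\phi=\mathsf S\rho$, where the Beurling transform $\mathsf S$ is unitary in $L^2(\CC)$. The equation $\rho+(\tilde P/P)\overline{\mathsf S\rho}=g/P$ in $B_{8R}$ is solved by a Neumann series, and $\norm\rho\le e^{3L}\norm{e^{-\tau x}g}$. It remains to use $\norm\phi_{L^2(B_{8R})}\le CR\norm\rho$ and $|\mathcal Gg|\le Ce^{\tau x+L}|\phi|$.
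\end{proof}

\begin{lem}\label{zeros}
There is a constant $A$ with the following property for all large $\tau$. If $\B f=0$ in $B_{8R}$ and $f$ vanishes at $N\ge A\log\tau$ distinct points of $B_R$, then
\[
\norm{e^{-\tau x}f}_{L^2(B_R)}\le\tau^{-1}\norm{e^{-\tau x}f}_{L^2(B_{8R})} .
\]
\end{lem}

\begin{proof}
Assume $\norm{e^{-\tau x}f}_{L^2(B_{8R})}=1$. By Lemma \ref{sim}, $e^{-\tau z}f^\sigma=e^s\Psi$, where $\Psi$ is holomorphic and vanishes at the given points $z_1,\dots,z_N$. Average the subharmonic function $\log|\Psi|$ over unit discs. Jensen's inequality and Lemma \ref{sb} give $|\Psi|\le e^{CR}$ on $\overline{B_{7R}}$. The maximum principle for $\Psi/\prod(z-z_j)$ then gives $|\Psi|\le3^{-N}e^{CR}$ in $B_R$.

By \eqref{b3} and $R\le\log\tau$, we obtain $|e^{-\tau x}f|\le3^{-N}\tau^{C_1}$ at the points of $B_R$ whose distance from $\Gamma$ is at least $\tau^{-5}$. The other points of $B_R$ have area at most $CR^2\tau^{-5}$. At these points $|e^{-\tau x}f|\le C\tau$, by the local boundedness estimate for the equations $\dv\sigma^{\pm1}\nabla(\cdot)=0$ on discs of radius $1/\tau$. Hence
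\[
\norm{e^{-\tau x}f}^2_{L^2(B_R)}\le CR^2\big(9^{-N}\tau^{2C_1}+\tau^{-3}\big).
\]
This is at most $\tau^{-2}$ when $A$ and $\tau$ are large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dim}]
For $f\in W$ write $|f|_\tau=\sum_j\norm{f_j}_\tau$, and put $g_j=f_j-\mathcal G_j\B_jf_j$ in $B_{8R}$. Then $\B_jg_j=0$. In particular $g_j$ is continuous, and it depends real-linearly on $f$.

The disc $B_{8R}$ is covered by a bounded number of $n\Lambda$-translates of $nQ$. Since $Re^{4L}=\tau^{o(1)}$, Lemma \ref{inv} gives, for large $\tau$,
\[
\sum_j\norm{e^{-\tau x}(f_j-g_j)}_{L^2(B_{8R})}\le\tau^{-1/4}|f|_\tau,\qquad
\sum_j\norm{e^{-\tau x}g_j}_{L^2(B_{8R})}\le C|f|_\tau .
\]
Fix $N=\lceil A\log\tau\rceil$ distinct points in $B_R$, with $A$ suitable for all the coefficients. If $\dim_\RR W>2mN$, there is $f\ne0$ in $W$ for which every $g_j$ vanishes at all these points. Lemma \ref{zeros} then gives $|f|_\tau\le(C\tau^{-1}+\tau^{-1/4})|f|_\tau$, which is impossible for large $\tau$.
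\end{proof}

\subsection{Application to the Maxwell system}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\omega\ne0$ is an eigenvalue of $\M_k$. Constants may now depend on $\omega$ and $k$. Choose the axes as in Section \ref{sec2} for both $\epsilon$ and $\mu$. Let $\mathcal N_\tau$ be the space of solutions $U=(E,H)\in[L^2_\tau]^6$ of \eqref{max}.

\emph{Step 1: a lower bound on $\dim\mathcal N_\tau$.} By Lemma \ref{floq}, for every $\xi\in\CC^2$ there is a solution $e^{i\xi\cdot(x,y)}U_\xi$ of \eqref{max}, with $U_\xi\neq0$ and $\Lambda$-periodic. Let $\Lambda^*$ be the lattice of vectors whose products with $\Lambda$ lie in $2\pi\mathbb Z$. Take $\xi=\xi'-i(\tau,0)$, where $\xi'$ runs over representatives of $n^{-1}\Lambda^*/\Lambda^*$. These $n^2$ solutions lie in $\mathcal N_\tau$. They are linearly independent, since their Floquet multipliers differ. Hence
\begin{equation}\label{low}
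\dim_\CC\mathcal N_\tau\ge n^2\ge(\log\tau)^{3/2}.
\end{equation}

\emph{Step 2: an upper bound.} By Fourier series, $\partial_x$ has an inverse on $L^2_\tau$ of norm $1/\tau$, which commutes with differentiation. Let $U\in\mathcal N_\tau$. The second and third components of the first equation in \eqref{max}, and the divergence of the second equation, read
\begin{gather}
\partial_xE_3=ikE_1-i\omega\mu H_2,\label{e1}\\
\partial_xE_2-\partial_yE_1=i\omega\mu H_3,\qquad
\partial_x(\epsilon E_1)+\partial_y(\epsilon E_2)=-ik\epsilon E_3 .\label{e2}
\end{gather}
The same relations hold with $(E,H,\epsilon,\mu)$ replaced by $(H,-E,\mu,\epsilon)$. By \eqref{e1} and its counterpart,
\begin{equation}\label{ax}
\norm{E_3}_\tau+\norm{H_3}_\tau\le C\tau^{-1}\norm U_\tau .
\end{equation}
Introduce the complex-valued potentials
\[
u:=\partial_x^{-1}E_1,\qquad v:=-\partial_x^{-1}(\epsilon E_2).
\]
By \eqref{e2} they belong to $H^1_\tau$, and
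\[
\epsilon u_x-v_y=-ik\,\partial_x^{-1}(\epsilon E_3),\qquad
\epsilon u_y+v_x=-i\omega\epsilon\,\partial_x^{-1}(\mu H_3).
\]
Put $f_1=\re u+i\re v$ and $f_2=\im u+i\im v$, with $\sigma_1=\sigma_2=\epsilon$. Define $f_3,f_4$ from $H$ in the same way, with $\sigma_3=\sigma_4=\mu$. By \eqref{belt} and \eqref{ax},
\begin{equation}\label{err}
\sum_j\norm{\B_jf_j}_\tau\le C\tau^{-2}\norm U_\tau .
\end{equation}

For a periodic function $g$ we have $\norm{\db g}=\norm{\partial g}$ on the period cell. So \eqref{belt} implies $\norm{\nabla g}\le C\norm{\B_jg}$. Taking $g=e^{-\tau x}f_j$ and using \eqref{rules}, we obtain
\[
\norm{\nabla f_j}_\tau\le C\big(\tau\norm{f_j}_\tau+\norm{\B_jf_j}_\tau\big).
\]
The components $E_1,E_2,H_1,H_2$ are bounded pointwise by $C\sum_j|\partial_xf_j|$. Together with \eqref{ax} and \eqref{err}, this gives
\[
\norm U_\tau\le C\tau\sum_j\norm{f_j}_\tau
\]
for large $\tau$. Thus the real-linear map $U\mapsto(f_1,\dots,f_4)$ is injective, and on its range
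\[
\sum_j\norm{\B_jf_j}_\tau\le C\tau^{-1}\sum_j\norm{f_j}_\tau .
\]
By Proposition \ref{dim}, $\dim_\RR\mathcal N_\tau\le C\log\tau$. This contradicts \eqref{low} as $\tau\to\infty$.

Hence $\M_k$ has no non-zero eigenvalues. Absolute continuity now follows from Lemma \ref{floq}(ii).
\end{proof}

\begin{rem}
The proof never divides by $\omega^2\epsilon\mu-k^2$. It therefore includes the light lines of the constituent materials, on which the usual reduction of \eqref{max} to a system for $(E_3,H_3)$ degenerates.
\end{rem}

\section{Appendix}

Here we prove the facts from Floquet theory which were used above. They are standard, cf.\ \cite{Ku}, and require only that $\epsilon$ and $\mu$ be measurable, periodic, and bounded between positive constants.

\begin{lem}\label{compact}
Let a sequence of fields $E$ on a flat two-dimensional torus be bounded in $L^2$, together with $\nabla_k\times E$. Suppose that $\nabla_k\cdot\epsilon E$ is precompact in $H^{-1}$. Then the sequence is precompact in $L^2$.
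\end{lem}

\begin{proof}
The bound on the curl shows that $E_3$ is bounded in $H^1$. It also shows that, in the Hodge decomposition $(E_1,E_2)=\nabla\phi+e$ with $\dv e=0$, the field $e$ is bounded in $H^1$. Hence $E_3$ and $e$ are precompact in $L^2$, and $\dv\epsilon\nabla\phi$ is precompact in $H^{-1}$. By coercivity, $\nabla\phi$ is precompact in $L^2$.
\end{proof}

For $\xi\in\CC^2$ let $\M(\xi)$ be the operator on $\Lambda$-periodic fields which is obtained from $\M_k$ by replacing $\nabla_k$ with $\nabla_k+i(\xi,0)$. Its domain does not depend on $\xi$, and $\M(\xi)-\M(0)$ is bounded and linear in $\xi$. The operator $\M_k$ is the direct integral of the self-adjoint operators $\M(\xi)$, with real $\xi$ ranging over a cell of the dual lattice.

\begin{lem}\label{floq}
{\rm(i)} If $\omega\ne0$ is an eigenvalue of $\M_k$, then it is an eigenvalue of $\M(\xi)$ for every $\xi\in\CC^2$.

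{\rm(ii)} If $\M_k$ has no non-zero eigenvalues, then it is absolutely continuous on $(\ker\M_k)^\perp$.
\end{lem}

\begin{proof}
Let $\omega\ne0$, and let $U_j$ be a bounded sequence with $(\M(\xi)-\omega)U_j\to0$. Taking divergences, we see that Lemma \ref{compact} applies to the electric parts and, with $\mu$ in place of $\epsilon$, to the magnetic parts. So $U_j$ has a convergent subsequence. Thus $\M(\xi)-\omega$ has closed range and finite-dimensional kernel. Its index is constant on the connected set $\CC^2\times(\CC\setminus\{0\})$, and is zero for real $\xi$ and non-real $\omega$. Hence we have an analytic family of Fredholm operators of index zero.

(i) The set of $\xi\in\CC^2$ for which $\M(\xi)-\omega$ has a kernel is locally the zero set of a holomorphic function. By assumption it meets $\RR^2$ in a set of positive measure. It is therefore all of $\CC^2$.

(ii) For real $\xi$, the non-zero spectrum of $\M(\xi)$ consists of isolated eigenvalues of finite multiplicity. By means of a Riesz projection, these are locally the roots of a monic polynomial whose coefficients are analytic in $\xi$. Outside a closed null set they are therefore real-analytic functions of $\xi$. None of these functions is constant on an open set, since its value would be an eigenvalue of $\M_k$. So their gradients are non-zero almost everywhere. Consequently, for each Borel null set $Z\subset\RR\setminus\{0\}$, the set of $\xi$ for which $\M(\xi)$ has an eigenvalue in $Z$ is null. The spectral projection of $\M_k$ on $Z$ thus vanishes.
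\end{proof}

\section{References}
\begingroup
\renewcommand{\section}[2]{}
\endgroup
\end{document}
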